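\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\begin{center}
{\LARGE Square-root law for the quantum Hall plateaus\\[.3\baselineskip]
of the disordered lattice model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The quantum Hall plateaus of the 2d tight-binding model with flux $\alpha$ per
cell and diagonal disorder of width $W$ are studied rigorously for
$\alpha\to0$. We prove that the plateau at energy $E$, $0<|E|<4$, survives in
the infinite system up to $W_*(E)=\sqrt{12\alpha}/(\pi\rho(E))$, where $\rho$ is
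the clean zero-field density of states. The spectral gaps close much earlier, at
$W$ of order $\alpha$. The states are exponentially localized and the Hall
conductivity is exactly quantized inside an explicit boundary in the $(E,W)$
plane. This boundary is sharp for the longitudinal conductivity at an energy
resolution far below the Landau level spacing. Critical states persist at least
up to $W=(8\sqrt3-o(1))\sqrt\alpha$.
\end{abstract}

\section{Introduction}
How much disorder a quantum Hall plateau can withstand in a weak magnetic field
is an old question. For electrons in the continuum the usual answer is that the
critical states levitate and cross the Fermi energy one at a time
\cite{Khm84,Lau84}.

For the lattice model the discussion has rested mainly on numerical work
\cite{LXN96,YB96,SW97}. A field-independent critical disorder was reported in
\cite{YB96}, whereas Sheng and Weng \cite{SW97} found $W_c\sim\sqrt\alpha$.
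Potempa, B\"aker and Schweitzer \cite{PBS98} supported the second view. At
$\alpha=1/8$ they saw the plateaus nearest to the band center go first, with
$\sigma_{xx}$ rising in the plateau regions and $\sigma_{xy}$ falling directly
to zero. Later work attributed such direct transitions to finite length scales
\cite{Huc00}, and found levitation on the lattice for correlated disorder
\cite{KPS01}.

The self-consistent Born approximation for high Landau levels gives a related
prediction: the gaps in the density of states close when the product of
cyclotron frequency and scattering time falls to $\pi/2$
\cite{And74,LA94,DMPZ12}. These gaps are an artifact of the approximation,
however. The true spectrum fills them, and the approximation does not determine
the nature of the states there.

Rigorous theory shows that localization implies quantization
\cite{BES94,AG98,RS01}, and that delocalized states separate different plateaus
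\cite{GKS07}, also when the tails of an unbounded potential fill the gaps
\cite{GKM09}. For the present model, the results known to us establish a plateau
only while a spectral gap is open, which requires $W=O(\alpha)$ \cite{BH22}. The
recent work of Panati, Rojas-Molina and Rossi \cite{PRR26} places a transition
somewhere between this scale and the strong-disorder threshold, which is of
order one.

In this paper we prove that the plateau at energy $E$ persists up to
\begin{equation}\label{Wstar}
W_*(E)=\frac{\sqrt{12\alpha}}{\pi\rho(E)} ,
\end{equation}
which exceeds the gap-closing disorder by a factor of order $\alpha^{-1/2}$. We
determine the energy window of localization for every $W<W_*$, and prove that
dissipation sets in exactly at its edge when $\sigma_{xx}$ is measured with an
energy resolution $\alpha^{1+\kappa}$. The value (\ref{Wstar}) is the one that
the criterion of \cite{And74,LA94} suggests. The new content is that it becomes
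a theorem on localization, quantization and conduction in the full model.

\section{Model and Method}
We take the Hamiltonian of \cite{PBS98} on the infinite square lattice, with
unit hopping and unit lattice constant,
\[
H=H_0+\sum_x\varepsilon_x|x\rangle\langle x|,\qquad
H_0=-(U_1+U_1^*+U_2+U_2^*).
\]
Here $(U_1\psi)(x)=\psi(x_1+1,x_2)$,
$(U_2\psi)(x)=e^{-ihx_1}\psi(x_1,x_2+1)$ and $h=2\pi\alpha$. The sign of the
hopping is a gauge choice, and $\alpha$ may be rational or irrational. The
$\varepsilon_x$ are independent and uniform on $[-W/2,W/2]$, with variance
$s^2=W^2/12$. The disorder average is $\E$, and $G(z)=(H-z)^{-1}$. Throughout,
$\alpha$ is sufficiently small and $W\le C\sqrt\alpha$. The positive constants
$c,C$ may change from line to line and depend only on the compact sets fixed in
the statements.

An operator $B$ in the $C^*$-algebra $\mathcal A$ generated by $U_1,U_2$ has a
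constant diagonal $\tau(B)=\langle x|B|x\rangle$. The functional $\tau$ is a
trace, and we write $\|B\|_\tau^2=\tau(B^*B)$. The velocities are
$J_j=-i(U_j-U_j^*)$. The rotation $(U_1,U_2)\to(U_2,U_1^*)$ preserves $\tau$ and
$H_0$, and sends $(J_1,J_2)$ to $(J_2,-J_1)$.

In units of $e^2/2\pi\hbar$ the Kubo formulas read
\begin{align*}
\sigma_{xx}(E,\eta)&=2\,\E\langle0|J_1\,\im G(E+i\eta)\,J_1\,
\im G(E+i\eta)|0\rangle,\\
\sigma_{xy}(E)&=\pm2\pi i\,\E\langle0|P_E\,[[x_1,P_E],[x_2,P_E]]|0\rangle .
\end{align*}
Here $P_E$ is the Fermi projection, and the sign is chosen so that the lowest
Landau band contributes $+1$. We say that $E$ is \emph{localized}, with length
$\xi$, if for some $C_0,\eta_0>0$
\begin{equation}\label{loc}
\sup_{0<|\eta|\le\eta_0}\E|G(x,y;E+i\eta)|^{1/4}\le C_0\,e^{-|x-y|/\xi}.
\end{equation}
An energy is \emph{critical} if it has no neighborhood on which (\ref{loc})
holds with common constants.

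On an interval, (\ref{loc}) implies pure point spectrum with exponentially
decaying eigenfunctions \cite{AM93,ASFH01}. At a single energy it implies that
$\E|P_E(x,y)|$ decays exponentially, with constants controlled by those in
(\ref{loc}), and that $\sigma_{xy}(E)$ is an integer \cite{BES94,AG98}. This
integer is constant along any path in the $(E,W)$ plane on which (\ref{loc})
holds uniformly \cite{RS01}. We also use the a priori bound \cite{AM93,ASFH01}
\begin{equation}\label{apriori}
\E_{\varepsilon_x,\varepsilon_y}|G_S(x,y;z)|^{\nu}\le C_\nu W^{-\nu},
\qquad 0<\nu<1 .
\end{equation}
It holds for the restriction of $H$ to any set $S$, for any $z$, and for any
values of the other site energies.

\paragraph{The clean system.}
At $\alpha=W=0$ the density of states is
$\rho(E)=\mathrm K(\sqrt{1-E^2/16})/2\pi^2$, with $\mathrm K$ the complete
elliptic integral. On $(-4,0)$ it increases from $1/4\pi$ to infinity. Put
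\[
N(E)=\int_{-4}^E\rho(E')\,dE',\qquad
\Lambda(E)=\mathrm{P.V.}\!\int\frac{\rho(E')\,dE'}{E'-E}.
\]
We need the semiclassical description of $H_0$ due to Helffer and Sj\"ostrand
\cite{HS88,HS90}; see also \cite{RB90}. Below any fixed negative energy, the
spectrum lies in Landau bands contained in
\begin{equation}\label{bands}
[e_j-C\alpha^2,\,e_j+C\alpha^2],\qquad N(e_j)=(j+\tfrac12)\alpha,
\quad j=0,1,\dots,
\end{equation}
and each band holds $\alpha$ states per site. By St\v reda's formula
\cite{Str82,RB90}, $\sigma_{xy}=n$ in the gap above the first $n$ bands. Up to
$O(\alpha^2)$, this gap has center $E_n$ and width $\omega_n$, where
\[
N(E_n)=n\alpha,\qquad \omega_n=\alpha/\rho(E_n).
\]
From now on $E_n$ lies in a fixed compact interval $I\subset(-4,0)$. Positive
energies follow from the symmetry of the model under $E\to-E$. Let
$R=(H_0-\zeta)^{-1}$ and $g(\zeta)=\tau(R)$.

\begin{lemma}\label{Lg}
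Uniformly for $\theta$ in compact subsets of
$\mathbb C\setminus(\pi/2+\pi\mathbb Z)$,
\[
g(E_n+\omega_n\theta/\pi)=\Lambda(E_n)+\pi\rho(E_n)\tan\theta+o(1).
\]
\end{lemma}

\begin{proof}
Fix a small $a>0$ and let $m=\lfloor a/\alpha\rfloor$. For $-m\le k<m$, the band
$n+k$ lies at $E_n+\omega_n(k+\frac12)+O(\alpha^2(1+k^2))$. It therefore
contributes $\rho(E_n)/(k+\frac12-\theta/\pi)+O(\alpha)$ to $g$. The sum over
$k$ is $\pi\rho(E_n)\tan\theta+O(a)+o(1)$.

The density of states measure of $H_0$ converges weakly to $\rho\,dE$, because
its moments converge. The rest of the spectrum thus contributes, up to $o(1)$,
the integral of $\rho(E')/(E'-E_n)$ over $|N(E')-n\alpha|>a$. This tends to
$\Lambda(E_n)$ as $a\to0$.
\end{proof}

The curvature of the Fermi line enters through the next estimate. Set
\[
A=\big((H_0-E_n)^2+\alpha^2\big)^{-1/4},\qquad \ell=\log(1/\alpha),
\]
so that $\|A\|\le\alpha^{-1/2}$ and $\|A^{-1}\|\le C$. We write
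$\|\cdot\|_{2\to q}$ for the operator norm from $l^2(\mathbb Z^2)$ to
$l^q(\mathbb Z^2)$.

\begin{lemma}\label{LA}
$\|A\|_{2\to6}\le C\ell^{1/2}$ and
$\|A\|_{2\to12/5}\le C\alpha^{-3/8}\ell^{1/8}$. In particular
$\tau(A^2)=\|A|x\rangle\|^2\le C\ell$.
\end{lemma}

\begin{proof}
We use a theorem of Koch, Tataru and Zworski \cite[Sect.~5]{KTZ07}. Let
$q(X,k)$ be a real symbol on $\mathbb R^2\times\mathbb R^2$, bounded with all
its derivatives. Suppose that $\nabla_kq\neq0$ on the curves $\{k:q(X,k)=0\}$
and that these curves have nonzero curvature. If $F$ is localized in a fixed
compact part of phase space up to $O(h^\infty)$, and if $\|F\|_2=O(1)$ and
$\|q(X,-ih\nabla)F\|_2=O(h)$, then $\|F\|_6=O(h^{-1/6})$. The bound is uniform
over symbols that satisfy the hypotheses uniformly.

Take $q=-2\cos k_1-2\cos(k_2-X_1)-E'$, with $E'$ in a compact subset of
$(-4,0)$. If $c_1,c_2$ denote the two cosines, the curvature times
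$|\nabla_kq|^3$ equals $8(c_1+c_2)(1-c_1c_2)$. This is at least $c$ on $q=0$, so
the hypotheses hold. We claim that
\begin{equation}\label{L6}
\|\psi\|_6\le C\alpha^{1/2}\big(\|\psi\|_2+\alpha^{-1}\|(H_0-E')\psi\|_2\big).
\end{equation}

First let $\psi$ be supported in $|x|\le C/h$, with the bracket in (\ref{L6})
equal to one. Choose a Schwartz function $\phi$ with compactly supported Fourier
transform and $\phi(x)=\delta_{x,0}$ on $\mathbb Z^2$, and put
\[
F(X)=h^{-1}\sum_x\psi(x)\,\phi(X/h-x).
\]
Then $F$ is localized in phase space and $\|F\|_2\le C$. The operator
$q(X,-ih\nabla)$ acts on the coefficients as $H_0-E'$, except that the phases
$e^{\mp ihx_1}$ are replaced by $e^{\mp iX_1}$. The difference of the phases is
at most $h|X/h-x|$, so $\|q(X,-ih\nabla)F\|_2\le Ch$. Since $\psi(x)=hF(hx)$,
the sampling inequality for band-limited functions gives
$\|\psi\|_6\le Ch^{2/3}\|F\|_6\le Ch^{1/2}$.

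For general $\psi$, use a smooth partition of unity on the scale $1/h$. Its
commutators with $H_0$ are $O(h)$, and each piece can be moved to the origin by
a magnetic translation. Summing the squared bounds proves (\ref{L6}).

Now split a vector $f$ into spectral pieces $f_j$ with energies in
$E_n+[j\alpha,(j+1)\alpha)$, $|j|\le c/\alpha$, and a remainder, on which $A$ is
bounded by $C$. By (\ref{L6}), $\|Af_j\|_6\le C(1+|j|)^{-1/2}\|f_j\|_2$. The
Cauchy--Schwarz inequality gives the first assertion. Interpolation with
$\|A\|\le\alpha^{-1/2}$ gives the second.
\end{proof}

\paragraph{Multiple scattering.}
For $|g|\le C$ we use the coherent-potential self-energy \cite{Sov67}, which is
explicit for the uniform distribution:
\begin{equation}\label{cpa}
\Sigma=\frac W2\coth\frac{gW}2-\frac1g=s^2g+O(W^4),\qquad
t_x=\frac{\varepsilon_x+\Sigma}{1+g(\varepsilon_x+\Sigma)} .
\end{equation}
Direct integration gives $\E t_x=0$. Moreover $|t_x|\le W$ and
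$v^2:=\E|t_x|^2=s^2(1+O(W))$. With $z=\zeta-\Sigma$ we have
$H-z=H_0-\zeta+(\varepsilon+\Sigma)$.

We regard random wave functions as vectors of
$\cH=l^2(\mathbb Z^2)\otimes L^2(\Omega)$, where $\Omega$ is the probability
space. Let $\E_x$ be the average over $\varepsilon_x$ alone, and let
$Q_x=1-\E_x$. These are commuting orthogonal projections. The eigenvalue of
$\cN=\sum_xQ_x$ is called the degree. Fix
\[
p=\lfloor\alpha^{-1/8}\rfloor,\qquad \delta=\alpha^{1/9},
\]
and let $\Pi_p$ project onto the subspace $\cH_p$ of degree at most $p$.

Let $t=\sum_xt_x|x\rangle\langle x|$ and $T=AtA$. The decomposition
$t_x=Q_xt_x\E_x+\E_xt_xQ_x+Q_xt_xQ_x$ gives
\[
T=T^++T^-+T^0 ,
\]
where the three terms raise, lower and preserve the degree. The adjoint of
$T^-$ is the raising operator built from $\bar t_x$.

Several ideas are borrowed here. Truncating a resolvent equation in the degree
is familiar from \cite{LQSY04}, and Fock-space operators are used for random
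matrices in \cite{BKN26}. The smallness of crossing terms is the mechanism of
\cite{BBH23}. For the Anderson model without a field it is deduced from $l^q$
bounds in \cite{BDH25}. We need it as a bound in operator norm.

\begin{lemma}\label{Lcross}
Let $t'_x=t'(\varepsilon_x)$ be a second family with mean zero and
$|t'_x|\le W$, and let $B\in\mathcal A$. Then, on $\cH_p$,
\[
\big\|(T'^+)^*BT^+-\E(\bar t'_0t_0)\,\tau(ABA)\,A^2\big\|\le\delta\|B\|,
\qquad \|T^0\|\le\delta .
\]
In particular $\|T^\pm\Pi_p\|\le C\ell^{1/2}$.
\end{lemma}

\begin{proof}
The operator $T^0$ commutes with every $Q_x$. On a joint eigenspace of the $Q_x$
in $\cH_p$ it is a sum of at most $p$ terms, each of norm at most $W\tau(A^2)$.
Hence $\|T^0\|\le Cp\alpha^{1/2}\ell\le\delta$.

Let $\|B\|=1$, $\tilde B=ABA$, $d_x=Q_xt_x\E_x$ and $d'_x=Q_xt'_x\E_x$. Then
\[
(T'^+)^*BT^+=\sum_{x,y}\tilde B(x,y)\,A|x\rangle\langle y|A\otimes d_x'^*d_y .
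\]
For $x=y$ we have $d_x'^*d_x=\E(\bar t'_0t_0)(1-Q_x)$. The $1$ gives the main
term. By the argument just used, the $Q_x$ contribute at most $Cp\alpha\ell^2$.

For $x\ne y$ the operators $d_x'^*$ and $d_y$ commute. The matrix element of
these terms between $\Psi,\Phi\in\cH_p$ is therefore
\[
\sum_{x\neq y}\tilde B(x,y)\,
\E\Big[\,\overline{(Ad_y^*\Psi)(x)}\;(Ad_x'^*\Phi)(y)\Big].
\]
By Lemma~\ref{LA}, every row and column of $\tilde B$ has $l^6$ norm at most
$C\ell$. Also
$\sum_x\|d_x'^*\Phi\|^2\le W^2\sum_x\|Q_x\Phi\|^2\le W^2p\|\Phi\|^2$. H\"older's
inequality in $y$ gives
\[
\sum_{x,y}|\tilde B(x,y)|\,\E|(Ad_x'^*\Phi)(y)|^2
\le C\ell\,\|A\|_{2\to12/5}^2W^2p\,\|\Phi\|^2
\le Cp\,\alpha^{1/4}\ell^{5/4}\|\Phi\|^2 .
\]
The same bound holds for the factor containing $\Psi$. The Cauchy--Schwarz
inequality completes the estimate, since $p\alpha^{1/4}\ell^{5/4}=o(\delta)$.
The last assertion is the case $B=1$.
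\end{proof}

We call $\zeta$ \emph{admissible with margin} $\gamma$, where
$c\alpha^{1/100}\le\gamma\le1$, if
\[
|\zeta-E_n|\le C\alpha,\quad
\operatorname{dist}(\zeta,\operatorname{spec}H_0)\ge c\alpha,\quad
|g|\le C,\quad s^2\tau(R^*R)\le1-\gamma .
\]
The last condition says that the ladder series converges. The central step of
the method is to show that no further condition is needed. Put
$D=\alpha^{-1/60}$ and $\eta_0=\exp(-\alpha^{-1/9})$.

\begin{proposition}
Let $\zeta$ be admissible, let $z=\zeta-\Sigma$, and let $f$ be a nonrandom
vector with $\|f\|_1\le2$. There is $\psi\in\cH$ with $\|\psi\|\le\alpha^{-1}$
and $\|(H-z)\psi-f\|\le\eta_0$. It has the form
\begin{equation}\label{form}
\psi=RA^{-1}(Af-T^+\Phi-\Xi),
\end{equation}
where $\Phi\in\cH_p$, $\|\Phi\|\le C\ell^{1/2}D$ and
$\|\Xi\|\le C\delta\ell D^3$. For $f=|0\rangle$ it satisfies
\begin{equation}\label{decay}
\E|\psi(x)|^2\le\alpha^{-2}e^{-c\gamma\alpha|x|}.
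\end{equation}
\end{proposition}

\begin{proof}
Let $K=R-g$. For any $\varphi\in\cH$, put $\psi=R(f-t\varphi)$ and
$\Delta=(1+Kt)\varphi-Rf$. Then $\psi=(1-gt)\varphi-\Delta$. Since
$(\varepsilon+\Sigma)(1-gt)=t$, it follows that
\begin{equation}\label{resid}
(H-z)\psi=f-(\varepsilon+\Sigma)\Delta .
\end{equation}
Write $\varphi=A\Phi$, $M=A^{-1}KA^{-1}$ and $\Phi_0=A^{-1}Rf$, so that
$\Delta=A[(1+MT)\Phi-\Phi_0]$. Admissibility gives
\begin{equation}\label{three}
\|A^{-1}RA^{-1}\|\le C,\qquad \tau(K)=0,\qquad v^2\tau(K^*K)\le1-\gamma/2 .
\end{equation}
Hence $\|M\|\le C$ and $\|\Phi_0\|\le C\ell^{1/2}$. We shall solve
\begin{equation}\label{gal}
\Pi_p(1+MT)\Phi=\Phi_0,\qquad \Phi\in\cH_p .
\end{equation}

\emph{Factorization.} For $1\le b\le1+\gamma/16$, let $X=b\,\Pi_pMT^+$ and
$Y=b^{-1}MT^-$. On $\cH_p$,
\begin{equation}\label{fact}
b^{\cN}\,\Pi_p(1+MT)\,b^{-\cN}=(1+Y)(1+X)-YX+MT^0 .
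\end{equation}
Because $\tau(AMA)=\tau(K)=0$, Lemma~\ref{Lcross} gives
\begin{equation}\label{small}
\|T^-MT^+\Pi_p\|\le C\delta .
\end{equation}
The last two terms of (\ref{fact}) therefore have norm at most $C\delta$.

\emph{Inversion of the factors.} Let $\Gamma=\alpha A^2+\lambda$, where
$\lambda=c\gamma/\ell$ with $c$ small. Then $\lambda\le\Gamma\le2$, and by
(\ref{three})
\[
v^2\tau(AM^*\Gamma MA)\le\alpha v^2\tau(K^*K)+C\alpha\lambda\ell
\le(1-\gamma/4)\,\alpha .
\]
Lemma~\ref{Lcross} with $B=M^*\Gamma M$ now yields, on $\cH_p$,
\[
(MT^+)^*\,\Gamma\,MT^+\le(1-\gamma/4)\,\alpha A^2+C\delta
\le(1-\gamma/4)\,\Gamma ,
\]
because $\delta=o(\lambda)$. The operator $\Gamma$ commutes with $\Pi_p$. Thus
$X$ has norm at most $1-\gamma/16$ in the scalar product defined by $\Gamma$,
and
\[
\|X^j\|\le C\lambda^{-1/2}(1-\gamma/16)^j .
\]
The same argument applies to $X'=\Pi_pM^*(T^-)^*$, since
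$\tau(KK^*)=\tau(K^*K)$. It controls $Y$ through
$(Y^*)^j=b^{-j}\Pi_p(T^-)^*X'^{\,j-1}M^*$. Summing the geometric series gives
\[
\|(1+X)^{-1}\|,\ \|(1+Y)^{-1}\|\le C\ell\gamma^{-3/2}\le D .
\]
Since $\delta D^2\to0$, the operator (\ref{fact}) has an inverse of norm at most
$2D^2$. So (\ref{gal}) has a unique solution, and
$\|b^{\cN}\Phi\|\le C\ell^{1/2}D^2$.

\emph{The residual.} By (\ref{gal}), $\Delta=AMT^+\Phi^{(p)}$, where
$\Phi^{(p)}$ is the component of degree $p$. With $b=1+\gamma/16$ we get
$\|\Delta\|\le\alpha^{-1}b^{-p}$. This is at most $\eta_0$, because
$\frac18-\frac1{100}>\frac19$. Equation (\ref{resid}) gives the asserted bound
on $(H-z)\psi-f$. Furthermore $\psi=RA^{-1}(Af-T\Phi)$ has norm at most
$C\alpha^{-1/2}\ell D^2\le\alpha^{-1}$.

\emph{The form} (\ref{form}). Take $b=1$ and $\Phi_1=(1+X)^{-1}\Phi_0$, so that
$\|\Phi_1\|\le C\ell^{1/2}D$. Since $T^-\Phi_0=0$, we have
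$T^-\Phi_1=-T^-X\Phi_1$. Then (\ref{small}) gives
$\|(T^-+T^0)\Phi_1\|\le C\delta\ell^{1/2}D$. Thus $\Phi_1$ solves (\ref{gal}) up
to an error of this size, and $\|\Phi-\Phi_1\|\le C\delta\ell^{1/2}D^3$. The
bounds on $\Phi$ and on $\Xi=(T^-+T^0)\Phi$ follow.

\emph{Spatial decay.} Let $f=|0\rangle$. For $\mu\in\mathbb C^2$ with
$|\mu|<c\gamma\alpha$, let
$H_\mu=e^{\mu\cdot x}H_0e^{-\mu\cdot x}\in\mathcal A$ and
$R_\mu=(H_\mu-\zeta)^{-1}$. We have $\|H_\mu-H_0\|\le C|\mu|$. The Neumann series
shows that $\|A^{-1}R_\mu A^{-1}\|$ and $\|R_\mu\|_\tau$ exceed their values at
$\mu=0$ by at most a factor $1+C|\mu|/\alpha$. Also $\tau(R_\mu)=g$ for
imaginary $\mu$, and hence for all $\mu$ by analyticity.

So (\ref{three}) holds with $R_\mu$ in place of $R$ if $c$ is small. The
construction above then gives a vector $\psi_\mu$, holomorphic in $\mu$, with
$\|\psi_\mu\|\le\alpha^{-1}$. For imaginary $\mu$, the operator $e^{\mu\cdot x}$
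is unitary and commutes with $t$ and $\Pi_p$. Equation (\ref{gal}) is equivalent
to $\Pi_p(1+Kt)\varphi=Rf$, so uniqueness gives
$\psi_\mu(x)=e^{\mu\cdot x}\psi(x)$. By analyticity this identity holds for real
$\mu$ as well. Choosing $\mu$ parallel to $x$ proves (\ref{decay}).
\end{proof}

\section{Results and Discussion}
Near the $n$th gap we measure disorder and energy by the variables $r$ and $u$,
\[
W=r\,W_*(E_n),\qquad E=E_n-s^2\Lambda(E_n)+\frac{\omega_n}{\pi}\,u ,
\]
with $W_*$ given by (\ref{Wstar}). The plateau region is
\[
\cP=\{(u,r):0\le r<1,\ |u|<u_*(r)\},\qquad
u_*(r)=\arccos r-r\sqrt{1-r^2}.
\]
The function $u_*$ decreases from $\pi/2$ to $0$. The neighboring plateaus
correspond to translates of $\cP$ by multiples of $\pi$ in $u$. Let $\cC$ be
what remains of the half plane $r>0$ when the closures of $\cP$ and of these
translates are removed. It contains all points with $r>1$.

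\begin{theorem}\label{T1}
Let $(u,r)$ range over a compact subset of $\cP$, and let $E_n\in I$. For all
sufficiently small $\alpha$, the energy $E$ is localized with length
$\xi\le C/\alpha$, and
\[
\sigma_{xy}(E)=n .
\]
The constants $C_0,\eta_0$ in (\ref{loc}) depend on $\alpha$, but can be chosen
independent of $n,u,r$.
\end{theorem}

\begin{theorem}\label{T2}
Fix $0<\kappa\le1/100$. Let $\eta=\alpha^{1+\kappa}$ and $E_n\in I$. For all
sufficiently small $\alpha$,
\begin{align*}
\alpha\,\sigma_{xx}(E,\eta)&\le C\alpha^{2\kappa}
&&\text{on compact subsets of }\cP,\\
c\le\alpha\,\sigma_{xx}(E,\eta)&\le C
&&\text{on compact subsets of }\cC .
\end{align*}
\end{theorem}

Both proofs start by solving $\zeta-\Sigma=E+i\eta$.

\begin{lemma}\label{Lz}
On a compact subset of $\cP$, for $\eta=0$ or $\eta=\alpha^{1+\kappa}$, there is
an admissible solution with margin $c$ and $|\im\zeta|\le C(\eta+\alpha^2)$. On
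a compact subset of $\cC$, for $\eta=\alpha^{1+\kappa}$, there is an admissible
solution with margin $c\alpha^\kappa$ and $\im\zeta\ge c\alpha$.
\end{lemma}

\begin{proof}
By compactness it suffices to treat sequences $\alpha\to0$ along which $E_n$,
$u$ and $r$ converge. We denote the limits of the last two again by $u,r$. Put
$\zeta=E_n+\omega_n\theta/\pi$ and note that $r^2=\pi^2\rho(E_n)s^2/\omega_n$.
By Lemma~\ref{Lg} and (\ref{cpa}), the equation converges locally uniformly to
\begin{equation}\label{scba}
\theta-r^2\tan\theta=u .
\end{equation}
By Hurwitz's theorem, any root of (\ref{scba}) outside $\pi/2+\pi\mathbb Z$ is a
limit of exact solutions. These solutions satisfy the first three conditions of
admissibility. Since $\im g=\im\zeta\,\tau(R^*R)$, they also satisfy
\begin{equation}\label{ward}
\im\zeta\,\big(1-s^2\tau(R^*R)\big)=\eta+O(\alpha^2).
\end{equation}

For $r<1$, the left side of (\ref{scba}) maps $|\theta|<\arccos r$ increasingly
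onto $|u|<u_*(r)$. At a root in this interval, differentiation of
Lemma~\ref{Lg} gives $s^2\tau(R^*R)\to r^2/\cos^2\theta<1$. Together with
(\ref{ward}), this proves the first claim.

For the second claim we follow Biane \cite{Bia97}. Write
$\theta=\theta_1+i\theta_2$. The function
\[
\frac{\im\tan\theta}{\theta_2}
=\sum_{k\in\mathbb Z}\frac1{|\theta-\pi(k+\frac12)|^2}
\]
decreases strictly in $\theta_2>0$, from $1/\cos^2\theta_1$ to $0$. If
$|\cos\theta_1|<r$, let $\theta_2>0$ be the point where it equals $r^{-2}$.
Otherwise let $\theta_2=0$. This defines a continuous periodic curve on which
$\theta-r^2\tan\theta$ is real and takes every real value. The points with
$\theta_2=0$ are mapped into $[-u_*,u_*]+\pi\mathbb Z$. Hence, for
$(u,r)\in\cC$, equation (\ref{scba}) has a root with $\theta_2>0$. The margin
then follows from (\ref{ward}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
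If $W<\alpha^2$, then $E$ has distance at least $c\alpha$ from the spectrum of
$H$, and (\ref{loc}) is the Combes--Thomas estimate. Assume $W\ge\alpha^2$, so
that the right side of (\ref{apriori}) is at most a power of $1/\alpha$. As in
\cite{Elg09}, we combine an approximate resolvent with (\ref{apriori}). We then
iterate as in \cite{ASFH01}.

Let $L=\lceil\alpha^{-10/9}\rceil$ and $S=\{|x|_\infty\le L\}$. Take $\psi$ from
the Proposition with $f=|0\rangle$, $z=E$ and $\gamma=c$, as Lemma~\ref{Lz}
permits. For $|\eta|\le\eta_0$,
\[
(H_S-E-i\eta)\,1_S\psi=|0\rangle+\chi,\qquad
\|\chi\|\le\alpha^{-C}e^{-c\alpha L},
\]
where (\ref{decay}) bounds the terms produced by the cutoff. Thus
$G_S(x,0)=\psi(x)-\sum_{y\in S}G_S(x,y)\chi(y)$. The Cauchy--Schwarz inequality
and (\ref{apriori}) with $\nu=1/2$ give
\begin{equation}\label{init}
\E|G_S(x,0)|^{1/4}\le\alpha^{-C}e^{-c\alpha L},\qquad |x|_\infty=L .
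\end{equation}

Let $S'=\{|x|_\infty\ge L+2\}$ and $y\in S'$. Two applications of the resolvent
identity give
\[
G(y,0)=\sum G_{S'}(y,x')\,H(x',x)\,G(x,w)\,H(w,w')\,G_S(w',0).
\]
Here $x$ and $w$ lie on the ring $|\cdot|_\infty=L+1$, while $x'\in S'$ and
$w'\in S$. We first average over $\varepsilon_x,\varepsilon_w$ using
(\ref{apriori}). The two outer factors are independent, so (\ref{init}) yields
\[
\E|G(y,0)|^{1/4}\le\alpha^{-C}e^{-c\alpha L}
\max_{|x'|_\infty=L+2}\E|G_{S'}(y,x')|^{1/4}.
\]

To return to the full resolvent, write
\[
G_{S'}(y,x')=G(y,x')+\sum_{w\notin S',\,w''\in S'}
G(y,w)\,H(w,w'')\,G_{S'}(w'',x').
\]
The entry $G(y,w)$ is a ratio of affine functions of each single site energy.
For such a ratio $\phi=\phi_1/\phi_2$ of a uniform variable, with suprema taken
over its range,
\[
\big(\E|\phi|^{1/2}\big)^{1/2}
\le C\Big(\frac{\sup|\phi_1|}{\sup|\phi_2|}\Big)^{1/4}\le C\,\E|\phi|^{1/4}.
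\]
Minkowski's inequality extends the comparison of the outer terms to two
variables. Averaging over $\varepsilon_{w''},\varepsilon_{x'}$, with the
Cauchy--Schwarz inequality and (\ref{apriori}), therefore bounds the
$\frac14$-moment of each summand by $\alpha^{-C}\,\E|G(y,w)|^{1/4}$.

Put $F(y)=\E|G(y,0)|^{1/4}$. By translation invariance, and because
$\alpha L\gg\ell$, we have shown that
\begin{equation}\label{iter}
F(y)\le e^{-c\alpha L}\max_{|w|_\infty\le L+2}F(y-w),\qquad y\in S'.
\end{equation}
The function $F$ is bounded by (\ref{apriori}). Iteration of (\ref{iter}) proves
(\ref{loc}) with $\xi\le C/\alpha$.

Finally, lower $r$ to zero at fixed $u$. Since $u_*$ is decreasing, these paths
stay in a compact subset of $\cP$, so (\ref{loc}) holds uniformly along them.
They end in the $n$th gap of $H_0$. Hence $\sigma_{xy}=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $z=E+i\eta$, take $\zeta$ from Lemma~\ref{Lz}, and write $J=J_1$. Let each
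of $G_1,G_2$ be $G(z)$ or $G(\bar z)$. Let $R_1,R_2$ be the corresponding clean
resolvents, at $\zeta$ or $\bar\zeta$. Since $\|G_j\|\le1/\eta$, the vector
$\psi$ of the Proposition differs from the exact solution by at most
$\eta_0/\eta$. This difference can be absorbed into $\Xi$. So both
$G_1^*J|0\rangle$ and $G_2|0\rangle$ have the form (\ref{form}).

Consequently $\E\langle0|JG_1JG_2|0\rangle$ is the matrix element, between the
two brackets of (\ref{form}), of
\[
B=A^{-1}R_1JR_2A^{-1},\qquad \|B\|\le C/\alpha .
\]
The two nonrandom terms give $\tau(JR_1JR_2)$. The cross terms between a
nonrandom vector and the range of a raising operator vanish. Applying the
rotation twice reverses $J$, so $\tau(ABA)=\tau(R_1JR_2)=0$. By
Lemma~\ref{Lcross}, the term with two raising operators is therefore at most
$C\delta\ell D^2\|B\|$. The terms containing $\Xi$ are at most
$C\delta\ell^2D^4\|B\|$. Since $\delta D^4=\alpha^{2/45}$, the four choices of
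$G_1,G_2$ combine to give
\begin{equation}\label{sxx}
\sigma_{xx}(E,\eta)=2(\im\zeta)^2\,\|RJR\|_\tau^2+O(\alpha^{-24/25}).
\end{equation}

By Lemma~\ref{Lz}, it remains to show that $\|RJR\|_\tau^2$ is of exact order
$\alpha^{-3}$. The upper bound follows from $\|R\|\le C/\alpha$ and
$\|R\|_\tau^2\le C/\alpha$, the latter being a consequence of (\ref{bands}).

For the lower bound, let $P$ project onto the Landau band at $e_n$. Then
$\tau(P)=\alpha$ and $\|(H_0-\zeta)P\|\le C\alpha$. Also
$\|[H_0,J]\|\le C\alpha$. Therefore
\[
\tau(PJ^2P)=\tau\big(PJ(H_0-\zeta)\cdot RJR\cdot(H_0-\zeta)P\big)
\le C\alpha^{5/2}\|RJR\|_\tau .
\]
With $Z_j=(1-U_j)^*(1-U_j)$ one has the identity
\[
J_1^2+J_2^2=-H_0(4+H_0)+Z_1Z_2+Z_2Z_1 .
\]
Here $Z_1Z_2+Z_2Z_1=2(1-U_1)^*Z_2(1-U_1)+O(\alpha)\ge-C\alpha$, and
$-H_0(4+H_0)\ge c$ on the range of $P$. By rotation symmetry it follows that
$\tau(PJ^2P)\ge c\alpha$. Hence $\|RJR\|_\tau\ge c\alpha^{-3/2}$.
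\end{proof}

Theorem~\ref{T1} also bounds the number of critical energies. Let $W_c(\alpha)$
be the infimum of those $W>0$ for which no critical energy exists.

\begin{corollary}
Let $W=w\sqrt\alpha$ with $0<w<8\sqrt3$ fixed. Define $E(w)\in(-4,0)$ by
$\rho(E(w))=\sqrt{12}/(\pi w)$. Then $H$ has at least
$(2N(E(w))-o(1))/\alpha$ distinct critical energies. Moreover
\[
\liminf_{\alpha\to0}\,W_c(\alpha)/\sqrt\alpha\ \ge\ 8\sqrt3 .
\]
\end{corollary}

\begin{proof}
Let $I$ be any compact subinterval of $(-4,E(w))$. For $E_n\in I$ and all
$W\le w\sqrt\alpha$ we have $r\le1-c$. By Theorem~\ref{T1}, $\sigma_{xy}=n$ on a
localized neighborhood of $E_n-s^2\Lambda(E_n)$. These energies increase with
$n$. Between two consecutive ones there is a critical energy, since otherwise
$\sigma_{xy}$ would be constant between them. Let $I$ exhaust $(-4,E(w))$ and
use the symmetry $E\to-E$. For the last assertion let $w$ increase to $8\sqrt3$.
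\end{proof}

These results give a quantitative form to the picture of \cite{PBS98}. Because
$\rho$ grows towards $E=0$, the threshold $W_*$ is smallest near the band
center. Conduction therefore invades the highest plateaus first, and the front
$E(w)$ moves down to the band edge as the disorder grows. In every compact
interval between the band edge and this front, the Hall staircase skips no
integer.

The flux $\alpha=1/8$ used in \cite{PBS98} is too large for our proofs, so a
comparison can only be indicative. At this flux (\ref{Wstar}) gives
$W_*\approx2.55$ at $E=-0.8$, where $\sigma_{xx}$ and $\sigma_{xy}$ were found
to cross at $W\approx2.8$. At the band edge it gives $W_*\approx4.9$, and the
last critical state was found to be close to extinction at $W=5$.

Theorem~\ref{T1} and the Corollary concern the infinite system at $\eta\to0$.
Theorem~\ref{T2} concerns the infinite system at a finite resolution, which
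corresponds to about $\alpha^{-\kappa}$ cyclotron periods. Scaling theory
predicts that most states in $\cC$ localize on much longer scales \cite{Huc00}.
We therefore do not claim that $8\sqrt{3\alpha}$ is also an upper bound for
$W_c$. Nor do we decide whether direct transitions from higher plateaus survive
at $\eta=0$. Plateaus of fixed index $n$, for which $E_n\to-4$, are not covered
either.

A qualitative upper bound would follow from localization at zero field. Suppose
that at $\alpha=0$, for a given $W$ and every $E$, the left side of (\ref{init})
decays faster than any power of $L$. At fixed $L$ it is continuous in $\alpha$
and $z$. The argument leading to (\ref{iter}) and compactness in $E$ then give
$W_c(\alpha)\le W$ for small $\alpha$. Exponential decay of finite-volume
fractional moments at every disorder is reported in the preprint \cite{OAI26},
as described in \cite{YY26}. We have not verified that result, and our theorems
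do not use it.

To conclude, the quantum Hall plateaus of the disordered lattice model have been
shown to survive up to $W_*(E)=\sqrt{12\alpha}/(\pi\rho(E))$ in weak fields,
long after their spectral gaps have closed. Asymptotically, the quantized window
occupies at least the fraction $(2/\pi)\,u_*(W/W_*)$ of the Landau level
spacing. Outside this window the longitudinal conductivity at resolution
$\alpha^{1+\kappa}$ is of order $1/\alpha$.

\end{document}
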